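\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{xcolor}
\usepackage{tikz}
\usetikzlibrary{decorations.pathreplacing}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dep}{dep}
\newcommand{\eps}{\varepsilon}

\title{Adjacency Labeling Schemes of Size $\log n+O(k^2)$\\ for Graphs of Treewidth $k$: A Short Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rotbart (2026) proved that $n$-vertex graphs of treewidth at most $k$ have adjacency labels of $\log n+2^{O(k^3)}(\log\log^\ast n+1)$ bits. We give a short, self-contained proof of a stronger bound, $\log n+O(k^2)$. In particular, graphs of bounded treewidth have induced-universal graphs with a linear number of vertices.

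The proof repeats one step. We remove a few vertices, called hubs, and lay out the remaining pieces side by side. A hub finds the pieces that it touches because their boundaries are arranged in a trie. It finds its neighbors inside a piece because every piece follows one of a few templates. Grouping the pieces by template leaves few templates for the whole, so the step can be applied again.
\end{abstract}

\section{Introduction}

An \emph{adjacency labeling scheme} stores a graph locally. Each vertex gets a bit string, its label, and a decoder that sees two labels and nothing else must tell whether the two vertices are adjacent. The \emph{size} of a scheme for a family of graphs is the length of the longest label used on its members with $n$ vertices. Distinct labels of $f(n)$ bits amount to an \emph{induced-universal graph} on $2^{f(n)}$ vertices, a graph in which every $n$-vertex member of the family is an induced subgraph~\cite{KNR92}. The term that follows $\log n$ therefore decides whether this graph has linear size.

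\subsection{Previous Work}

For trees, Alstrup and Rauhe~\cite{AR02} reached $\log n+O(\log^\ast n)$ bits by a recursive decomposition into clusters, and Alstrup, Dahlgaard and Knudsen~\cite{ADK17} reached $\log n+O(1)$.

For treewidth at most $k$, Gavoille and Labourel~\cite{GL07} obtained $\log n+O(k\log\log(n/k))$ bits and a lower bound of $\log n+\Omega(k)$, and raised the question whether the lower bound is tight. The work closest to ours is that of Rotbart~\cite{Rot26a}, whose scheme has size
\begin{equation}\label{eq:old}
\log n+2^{O(k^3)}(\log\log^\ast n+1).
\end{equation}
That paper leaves open whether the second term can be made independent of $n$ for $k\ge2$, and whether it can be made polynomial in $k$.

Schemes for bounded treewidth also underlie those of size $(1+o(1))\log n$ for planar graphs~\cite{DEGJMM21} and for proper minor-closed families~\cite{DGJMMW26}. For planar graphs the second term is now $O(\log\log n)$~\cite{Rot26b}.

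\subsection{Our Contribution}

We give a simpler proof of~\eqref{eq:old}, which also removes the factor that grows with $n$ and the exponential dependence on $k$.

\begin{theorem}\label{thm:main}
For every $k\ge1$, graphs of treewidth at most $k$ have an adjacency labeling scheme of size $\log n+O(k^2)$, where the implied constant is absolute.
\end{theorem}

The labels are distinct, so the following holds as well.

\begin{corollary}\label{cor:universal}
For all $k,n\ge1$, the $n$-vertex graphs of treewidth at most $k$ have an induced-universal graph with $2^{O(k^2)}n$ vertices.
\end{corollary}

For fixed $k$, the theorem is optimal up to an additive constant and the corollary up to a constant factor. As in~\cite{Rot26a}, the construction uses hash functions that are shown to exist by counting, and we make no claim about running time.

\paragraph{What is new.} In~\cite{Rot26a}, a vertex recognizes an earlier neighbor by a nesting depth. To keep this depth small, heavy subtrees are moved and the broken intervals are repaired. One must then bound the depth and the number of repairs, locate every moved interval, choose the alignments as a fixed point, and pay for them by a charging argument with three cases. None of these steps occurs here. We strengthen the induction hypothesis instead: the neighbors that a subtree offers to its boundary must sit at positions prescribed by one of a few \emph{templates}. A vertex then needs no information about its neighbors on higher levels of the recursion, since they can recognize it by its position.

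\subsection{Our Methods}

Every vertex gets a position and a set of positions, and two vertices are adjacent when the position of one is in the set of the other. We must draw all these pairs from a fixed collection of size $2^{O(k^2)}n$. A subtree with fewer than $N$ vertices is cut into \emph{hubs} and into \emph{pieces} with fewer than $s$ vertices, where $\log s$ is polynomial in $\log\log N$. Hubs are so rare that each can spend almost $\log s$ extra bits on its set. These bits must say which pieces the hub touches, and where its neighbors are inside them. For the first task, we read the boundary of a piece as a word and number the pieces along the trie of these words. A hub ends at most $2^{O(k)}$ prefixes, and each prefix is an interval with a short description. For the second task, we group the pieces by their templates and by the outer boundary vertices that they touch. The rounded sizes of the groups then determine the template of the whole subtree.

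Several tools are borrowed. The balanced tree of Lemma~\ref{lem:tree} is a variant of standard balanced tree decompositions~\cite{BH98}, and Lemma~\ref{lem:hubs} is the idea of~\cite{GL07}. The recursion through $O(\log^\ast n)$ levels follows~\cite{AR02}. Aligned positions and roundings with summable errors are used in~\cite{ADK17}, and passing a short summary of each part up a recursion is familiar from succinct data structures~\cite{Pat08}. Labels for cliques, the role played here by the numbers of the pieces, appear in~\cite{DGJMMW26}. Lemmas~\ref{lem:slots} and~\ref{lem:pack} are simplified forms of the slot graphs and slot structures of~\cite{Rot26a}, which build on cuckoo hashing with several choices~\cite{FPSS05}; the repairs in~\cite{Rot26a} are also shared along a trie. We prove everything that we use, apart from Hall's theorem. Two routine proofs are in Appendix~\ref{app:prelim}.

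\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{0,\dots,m-1\}$, take logarithms to base two, and let $K=6k+9$. All constants in $O(\cdot)$ are absolute. For a set $C$ of vertices of a graph $G$, the \emph{boundary} $\partial C$ is the set of vertices outside $C$ with a neighbor in $C$. In a rooted tree $T$, a \emph{subtree} always means a set $T_v$ consisting of a vertex $v$ and all its descendants.

\subsection{Balanced Trees}

\begin{lemma}\label{lem:tree}
For every graph $G$ of treewidth at most $k$ there is a rooted tree $T$ on $V(G)$ such that
\begin{enumerate}[label=(\alph*),nosep]
\item every edge of $G$ joins a vertex to one of its ancestors, and no vertex has more than nine children;
\item $|\partial T_v|\le K$ for every $v$;
\item $|T_w|\le|T_v|/2$ whenever $w$ is a descendant $K$ levels below $v$.
\end{enumerate}
\end{lemma}

The proof, by repeated separation, is in Appendix~\ref{app:prelim}. Below, ``every subtree'' ranges over the subtrees of all pairs $(G,T)$ with these properties. An object is \emph{fixed} if it does not depend on $G$, $T$ or the subtree.

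By (a), the boundary of a subtree $R$ consists of ancestors of its root. We list it from the top down as $b_1,b_2,\dots$. The \emph{trace} of $v\in R$ is $\tr_R(v)=\{i:vb_i\in E(G)\}$. We identify the subsets of $\{1,\dots,K\}$ with the numbers in $[2^K]$.

Given a threshold $s$, a vertex $u\in R$ is a \emph{hub} if $|T_u|\ge s$. The \emph{pieces} are the maximal subtrees in $R$ with fewer than $s$ vertices. They partition the vertices of $R$ that are not hubs, and no edge joins two of them.

\begin{lemma}\label{lem:pieces}
\begin{enumerate}[label=(\alph*),nosep]
\item A subtree $R$ has at most $1+18K|R|/s$ pieces.
\item The boundary of a piece $P$ consists of vertices of $\partial R$, followed by hubs. If $u$ is one of these hubs, then every vertex of $\partial P$ above $u$ is in $\partial T_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:tree}(c), a vertex lies in at most $K$ subtrees with size in $[x,2x)$. So $R$ contains at most $K|R|/x$ such subtrees. Summing over $x=s,2s,4s,\dots$ gives at most $2K|R|/s$ hubs. Every piece is $R$ itself or is rooted at a child of a hub.

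(b) A vertex of $\partial P$ outside $R$ is in $\partial R$, and one inside $R$ is a hub by the maximality of $P$. A vertex of $\partial P$ above $u$ lies outside $T_u$ and has a neighbor in $P\subseteq T_u$.
\end{proof}

\subsection{Layouts and Templates}

A \emph{tag} is a pair $(p,S)$ of an integer $p$, its \emph{position}, and a finite set $S$ of integers. Tags $(p,S)$ and $(p',S')$ are \emph{adjacent} if $p\in S'$ or $p'\in S$. To \emph{shift} a tag is to add the same integer to $p$ and to all elements of $S$. A \emph{template} is a finite word $\omega$ whose letters are subsets of $\{1,\dots,K\}$, indexed by the positions in $[|\omega|]$.

\begin{definition}\label{def:layout}
A \emph{layout} of a subtree $R$ on a template $\omega$ gives every $v\in R$ a tag $(p(v),S(v))$, with distinct positions $p(v)\in[|\omega|]$ and with $S(v)\subseteq[|\omega|]$, such that
\begin{enumerate}[label=(\roman*),nosep]
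\item two distinct vertices of $R$ are adjacent in $G$ if and only if their tags are adjacent;
\item the letter of $\omega$ at $p(v)$ is $\tr_R(v)$.
\end{enumerate}
\end{definition}

We first place the hubs. Once they have positions, the \emph{record} of a hub $u$ is the sequence of the positions of the vertices of $\partial T_u\cap R$, from the top down, followed by $p(u)$. These vertices are all hubs.

\begin{lemma}[hubs]\label{lem:hubs}
Let $s$ and $N=2^L\ge2$ be powers of two with $s\le N$. In every subtree $R$ with $|R|<N$, the hubs can be given distinct positions $p(u)\in[2^KKLN/s]$ with $p(u)\bmod 2^K=\tr_R(u)$, such that all records belong to a fixed set of size $(N/s)(2^KL)^{O(K)}$.
\end{lemma}
\begin{proof}
Number $R$ in preorder from $1$, so that each subtree is an interval. For a hub $u$, let $z(u)$ be the number in the interval of $T_u$ that is divisible by the highest power of two, say $2^{i(u)}$. It is the only multiple of $2^{i(u)}$ there, since one of two consecutive multiples is divisible by $2^{i(u)+1}$. As $|T_u|\ge s$, it is a multiple of $s$. The depth $\dep(u)$ of $u$ in $R$ is less than $KL$ by Lemma~\ref{lem:tree}(c). Let
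\[
p(u)=2^K\bigl(KL\cdot z(u)/s+\dep(u)\bigr)+\tr_R(u).
\]
These positions are distinct, because subtrees of equal depth are disjoint.

If $v\in R$ is $u$ or an ancestor of $u$, then the interval of $T_v$ contains $z(u)$. Hence $z(v)$ is $z(u)$ rounded up or down to a multiple of $2^{i(v)}$, where $i(v)<L$. There are at most $N/s$ choices for $z(u)$. Given $z(u)$, each of the at most $K+1$ entries of the record has at most $2L\cdot KL\cdot2^K$ possible values.
\end{proof}

Let $S^\uparrow(u)$ be the set of positions of the neighbors of $u$ in $\partial T_u\cap R$. It is one of at most $2^K$ subsets of the record, and two hubs are adjacent exactly when their tags $(p,S^\uparrow)$ are. For $s=1$ every vertex is a hub, which gives the base of our induction.

\begin{corollary}\label{cor:base}
Let $N=2^L\ge2$, and let $\omega$ be a template of length at least $2^KKLN$ whose letter at each position $p$ is $p\bmod2^K$. Every subtree with fewer than $N$ vertices has a layout on $\omega$ with tags from a fixed set of size $N(2^KL)^{O(K)}$.
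\end{corollary}

\subsection{Numbering Words}

Let $N=2^L\ge4$ and $\eps=1/L$, and call the elements of $[N]$ \emph{keys}. Note that $(1+\eps)^L\ge2$. The three lemmas below do not refer to graphs, and only the last is used later. The first follows from Hall's theorem and a union bound; see Appendix~\ref{app:prelim}.

\begin{lemma}[slots]\label{lem:slots}
Let $D=L(2L+4)$ and $1\le M\le8N$. There is a function $h_M:[N]\times[D]\to[M]$ such that every set $X$ of keys with $(1+\eps)(|X|-1)\le M$ has a map $\chi:X\to[D]$ for which the values $h_M(q,\chi(q))$, $q\in X$, are distinct.
\end{lemma}

We fix these functions. In the next two lemmas, intervals are real and half-open.

\begin{lemma}[packing]\label{lem:pack}
Every key $q$ has a fixed list $\mathcal J(q)$ of $L^{O(1)}$ intervals with the following property. If some keys $q$ are given positive integer weights $w_q$ of total $W\le N$, then there are pairwise disjoint intervals $J_q\in\mathcal J(q)$ inside $[0,(1+\eps)^3W)$ such that $J_q$ has length at least $w_q$.
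\end{lemma}
\begin{proof}
Let $\hat x$ denote $x$ rounded up to a power of $1+\eps$. For $1\le x\le N$ it takes at most $r=L^2+1$ values. Let $\delta=\eps\hat W/r$, and group the keys into classes by $\hat w_q$. A class of $m$ keys with rounded weight $w$ gets a segment whose length is $(1+\eps)mw$, rounded up to a multiple of $\delta$. Placed one after another from $0$, the segments have total length at most
\[
(1+\eps)^2W+r\delta\le(1+\eps)^3W\le8W.
\]
Cut the segment of the class, from the left, into as many slots of length $w$ as fit. Their number $M$ satisfies $(1+\eps)m-1<M\le8N$, so Lemma~\ref{lem:slots} gives the keys of the class distinct slots $J_q$.

The interval $J_q$ is determined by $q$ together with $\hat W$, $w$, $\chi(q)$ and the two ends of the segment. The ends are multiples of $\delta$ in $[0,8W]$, so each has at most $8r/\eps+1$ possible values. This leaves $L^{O(1)}$ possibilities for each $q$.
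\end{proof}

\begin{lemma}[numbering]\label{lem:number}
Let $\rho=(1+\eps)^{3K}$. Every non-empty word $\pi$ of at most $K$ keys has a fixed list $\mathcal I(\pi)$ of $L^{O(K)}$ intervals with the following property. Let $\pi_1,\dots,\pi_m$ be words of $K$ keys, not necessarily distinct, with $m\le N$. Then there are distinct integers $y_1,\dots,y_m\in[0,\rho m)$, and for every non-empty prefix $\pi$ of these words an interval $I(\pi)\in\mathcal I(\pi)$ inside $[0,\rho m)$, such that
\[
y_j\in I(\pi)\quad\text{if and only if}\quad\pi\text{ is a prefix of }\pi_j.
\]
\end{lemma}
\begin{proof}
Let $\beta=(1+\eps)^3$, and let $m(\pi)$ count the words with prefix $\pi$. We construct $I(\pi)$ with length at least $\beta^{K-|\pi|}m(\pi)$, starting with $[0,\rho m)$ for the empty word. Suppose that $|\pi|<K$ and that $I(\pi)$ has left end $x$. Apply Lemma~\ref{lem:pack} to the keys $q$ with $m(\pi q)>0$, with weights $m(\pi q)$, and let
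\[
I(\pi q)=x+\beta^{K-|\pi|-1}J_q .
\]
These intervals are long enough, disjoint, and contained in $I(\pi)$. For $|\pi|=K$, the interval $I(\pi)$ contains at least $m(\pi)$ integers, which we give to the words equal to $\pi$. The equivalence holds because distinct prefixes of equal length have disjoint intervals. Finally, $I(q_1\cdots q_i)$ is determined by one interval from each of $\mathcal J(q_1),\dots,\mathcal J(q_i)$.
\end{proof}

\section{The Layout}\label{sec:layout}

This section states the induction hypothesis and describes the step. Figure~\ref{fig:layout} shows the resulting layout.

\subsection{Kits}

\begin{definition}\label{def:kit}
An \emph{$(s,t)$-kit of stretch $c$} consists of a power of two $g$, its \emph{period}, a fixed set $\Lambda$ of tags that is closed under shifts by multiples of $g$, and a fixed set $\Omega$ of at most $t$ templates whose lengths are multiples of $g$. We require that every subtree $R$ with $|R|<s$ has a layout with tags in $\Lambda$ on a template in $\Omega$ of length at most
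\[
c\,(|R|+s/\log t).
\]
The \emph{density} of the kit is the number of tags in $\Lambda$ with position in $[g]$, divided by $g$.
\end{definition}

Let $C_0$ be a sufficiently large absolute integer constant, and define the powers of two
\[
t_0=2^{C_0K},\qquad t_{j+1}=2^{t_j^3},\qquad s_j=2^{t_j^7}.
\]
Thus $K2^K\le t_0$, and we may use any inequality in $t$ alone that holds for all large $t$.

\begin{theorem}\label{thm:step}
Let $N$ be a power of two with $s_j^2\le N\le s_{j+1}^2$. If there is an $(s_j,t_j)$-kit of density $d$ and stretch $c$, where $1\le c\le t_j^{10}$, then there is an $(N,t_{j+1})$-kit of density at most $d+1/t_j$ and stretch $c'=c\,e^{19K/\log t_j}$.
\end{theorem}

The proof takes the rest of this section and the next. Write $s=s_j$, $t=t_j$ and $L=\log N$, so that $2t^7\le L\le2^{8t^3}$. Let $(g,\Lambda,\Omega)$ be the given kit. We discard its templates longer than $2cs$, which are never needed. The new period is $g'=N/t^6$. Since $N\ge s^2$ and $s=2^{t^7}$,
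\begin{equation}\label{eq:period}
g\le2cs\le g'\qquad\text{and}\qquad 2^KKLN/s\le g'.
\end{equation}
In particular, $g$ divides $g'$.

\subsection{Placing Hubs and Pieces}

Let $R$ be a subtree with $|R|<N$ and boundary $b_1,b_2,\dots$. We split it into hubs and pieces with threshold $s$, and proceed as follows.

\begin{enumerate}[label=(L\arabic*)]
\item \emph{Hubs.} Give the hubs the positions of Lemma~\ref{lem:hubs}. By~\eqref{eq:period} they lie in $[g']$, the \emph{hub region}.

\item \emph{Types and words.} For every piece $P$, take a layout from the given kit, on a template $\omega_P$. The \emph{type} of $P$ is $(\omega_P,A_P)$, where $A_P=\{i:b_i\in\partial P\}$. There are at most $t2^K\le t^2$ possible types. The \emph{word} of $P$ lists the positions of the hubs in $\partial P$ from the top down. It is padded to length $K$ with the key $N-1$, which is not the position of a hub.

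\item \emph{Pieces.} For each type $\theta=(\omega,A)$, apply Lemma~\ref{lem:number} to the words of its $m_\theta$ pieces. This gives numbers $y_P$ and intervals $I_\theta(\pi)$. The type gets a \emph{region} whose length $\ell_\theta$ is $\lceil\rho m_\theta\rceil|\omega|$, rounded up to a multiple of $g'$. The regions follow the hub region, in a fixed order of the types. Cut the region of $\theta$, from the left, into \emph{cells} $0,1,2,\dots$ of length $|\omega|$, and shift the layout of each piece $P$ of type $\theta$ into cell $y_P$.

\item \emph{Sets of hubs.} The set $S(u)$ of a hub $u$ consists of $S^\uparrow(u)$ and the following positions. Let $\theta=(\omega,A)$ be a type, and let $\pi$ be a prefix of the word of a piece of type $\theta$ such that $\pi$ ends in $p(u)$. In every cell of the region of $\theta$ whose number is in $I_\theta(\pi)$, include the positions at which the letter of $\omega$ contains $|A|+|\pi|$.

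\item \emph{The new template $\omega'$.} At a position $p$ of the hub region, the letter is $p\bmod2^K$. The region of a type $(\omega,A)$ with $A=\{a_1<a_2<\cdots\}$ is filled with copies of $\omega$, the last possibly cut short, in which each letter $X$ is replaced by $\{a_i:i\in X,\ i\le|A|\}$.
\end{enumerate}

\begin{figure}[t]
\centering
\begin{tikzpicture}[x=1cm,y=1cm,font=\scriptsize]
\draw[thick] (0,0) rectangle (13,0.6);
\foreach \x in {1.5,8.3,12} \draw[thick] (\x,0)--(\x,0.6);
\node at (0.75,0.3) {hubs};
\node at (12.5,0.3) {$\cdots$};
\foreach \x in {2.3,3.1,3.9,4.7,5.5,6.3,7.1,7.9,9.4,10.5,11.6} \draw[gray] (\x,0)--(\x,0.6);
\foreach \x in {3.25,3.4,3.7,4.05,4.2,4.5,4.85,5.0,5.3,9.6,10.1,10.25} \fill (\x,0.3) circle (1.3pt);
\draw[decorate,decoration={brace,amplitude=4pt}] (1.55,0.7)--(8.25,0.7) node[midway,above=4pt] {region of type $\theta$};
\draw[decorate,decoration={brace,amplitude=4pt}] (8.35,0.7)--(11.95,0.7) node[midway,above=4pt] {region of type $\theta'$};
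\draw[decorate,decoration={brace,amplitude=4pt,mirror}] (3.1,-0.1)--(5.5,-0.1) node[midway,below=4pt] {$I_\theta(\pi)$};
\draw[decorate,decoration={brace,amplitude=4pt,mirror}] (9.4,-0.1)--(10.5,-0.1) node[midway,below=4pt] {$I_{\theta'}(\pi')$};
\end{tikzpicture}
\caption{One step of the construction. Each cell holds at most one piece, and all pieces of a region share a template. The dots are positions in the set of a hub $u$. They repeat one pattern along an interval of cells, for each prefix that ends in $p(u)$.}\label{fig:layout}
\end{figure}

The new kit has period $g'$. Its set $\Omega'$ consists of all templates $\omega'$ that arise in this way. Its set $\Lambda'$ consists of $\Lambda$ and of all tags of hubs that arise, together with their shifts by multiples of $g'$. Cells start at multiples of $g$, so the shifted tags of the pieces remain in $\Lambda$.

\section{Correctness and Size}\label{sec:bounds}

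\subsection{Correctness}

\begin{lemma}\label{lem:correct}
The tags form a layout of $R$ on $\omega'$.
\end{lemma}
\begin{proof}
The positions are distinct, and all positions and sets lie in $[|\omega'|]$. Property (ii) holds for hubs by Lemma~\ref{lem:hubs}. Let $v$ lie in a piece $P$ of type $\theta=(\omega,A)$. By Lemma~\ref{lem:pieces}(b), the first $|A|$ vertices of $\partial P$ are $b_{a_1},b_{a_2},\dots$, and they include all neighbors of $v$ in $\partial R$. So the replacement in (L5) turns $\tr_P(v)$ into $\tr_R(v)$.

We turn to (i). It holds within a piece by hypothesis. Different pieces are not joined by an edge, and their tags are confined to different cells. It holds for two hubs because $S(u)$ meets the hub region in $S^\uparrow(u)$.

It remains to consider a hub $u$ and a vertex $v\in P$ as above. Since $S(v)$ lies in the cell of $P$, their tags are adjacent exactly when $p(v)\in S(u)$. By (L4) and Lemma~\ref{lem:number}, this happens exactly when the word of $P$ has a prefix $\pi$ that ends in $p(u)$ and satisfies $|A|+|\pi|\in\tr_P(v)$. The prefix of length $i$ ends in $p(u)$ if and only if $u$ is vertex number $|A|+i$ of $\partial P$. So the condition says that $u$ is in $\partial P$ and that its index there belongs to $\tr_P(v)$. This means $uv\in E(G)$.
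\end{proof}

\subsection{Length and Number of Templates}

\begin{lemma}\label{lem:length}
We have $|\omega'|\le c'(|R|+N/\log t_{j+1})$ and $|\Omega'|\le t_{j+1}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pieces}(a),
\[
\sum_P|\omega_P|\le c\Bigl(|R|+\Bigl(1+\frac{18K|R|}{s}\Bigr)\frac{s}{\log t}\Bigr)\le c\,e^{18K/\log t}|R|+cs .
\]
By~\eqref{eq:period}, a type $\theta=(\omega,A)$ has $\ell_\theta\le\rho m_\theta|\omega|+2g'$. Since $L\ge2t^7$, the factor $\rho\le e^{3K/L}$ is at most $e^{K/\log t}$ and at most $2$. Therefore
\[
|\omega'|\le g'+2t^2g'+\rho\sum_P|\omega_P|\le c'|R|+(2t^2+2)g'\le c'|R|+N/t^3 .
\]
The first claim follows, as $t^3=\log t_{j+1}$ and $c'\ge1$.

By (L5), $\omega'$ is determined by the at most $t^2$ lengths $\ell_\theta$. Each is a multiple of $g'$ that is at most $2c'N=2c't^6g'$. Since $c'\le e^{19}t^{10}$, each has at most $t^{17}$ possible values. So there are at most $t^{17t^2}\le2^{t^3}=t_{j+1}$ vectors $(\ell_\theta)$.
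\end{proof}

\subsection{Number of Tags}

\begin{lemma}\label{lem:tags}
At most $g'/t$ different tags are given to hubs, over all subtrees $R$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pieces}(b), every prefix $\pi$ used for a hub $u$ in (L4) is a subsequence of the record of $u$ that contains its last entry. There are at most $2^K$ such subsequences. The tag of $u$ is thus determined by:
\begin{itemize}[nosep]
\item its record and the set $S^\uparrow(u)$, with $(N/s)(2^KL)^{O(K)}$ possibilities;
\item the vector $(\ell_\theta)$, with at most $2^{t^3}$ possibilities;
\item for each of the at most $t^22^K$ pairs of a type $\theta$ and such a subsequence $\pi$, whether it is used in (L4), and if so the interval $I_\theta(\pi)\in\mathcal I(\pi)$, with $L^{O(K)}$ possibilities per pair.
\end{itemize}
Since $K2^K\le t$ and $\log L\le8t^3$, the product is at most $(N/s)2^{O(t^6)}$. This equals $g't^62^{O(t^6)-t^7}$, which is at most $g'/t$.
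\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
The lengths of the new templates are multiples of $g'$. By Lemmas~\ref{lem:correct} and~\ref{lem:length}, $(g',\Lambda',\Omega')$ is an $(N,t_{j+1})$-kit of stretch $c'$. The positions in $[g']$ carry $dg'$ tags of $\Lambda$, and one shift of each tag of a hub. By Lemma~\ref{lem:tags}, the density is at most $d+1/t$.
\end{proof}

\section{Labels}\label{sec:labels}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:universal}]
Let $N$ be the power of two with $n<N\le2n$. We find a set $U_N$ of $2^{O(k^2)}N$ tags, depending only on $k$ and $N$, such that the tree $T$ of every $n$-vertex graph of treewidth at most $k$ has a layout with tags in $U_N$. If $N<s_0^2$, Corollary~\ref{cor:base} provides this set, since $\log N<2t_0^7=2^{O(k)}$.

Otherwise, choose $j$ with $s_j^2\le N<s_{j+1}^2$. Apply Corollary~\ref{cor:base} to the size $s_0$, with one template of length $g=t_0^8s_0$, and close its set of tags under shifts by multiples of $g$. This gives an $(s_0,t_0)$-kit of stretch $t_0^9$ and density $d_0\le(2^Kt_0^7)^{O(K)}=2^{O(k^2)}$.

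Now apply Theorem~\ref{thm:step} to reach the sizes $s_1,\dots,s_j$ in turn, and then $N$. This is allowed because $s_{i+1}\ge s_i^2$ and the stretch stays small. Indeed, $\log t_0\ge K$ and $\log t_{i+1}\ge2\log t_i$, so $\sum_iK/\log t_i\le2$ and every stretch is at most $e^{38}t_0^9\le t_0^{10}$. The last kit has stretch $c\le t_0^{10}=2^{O(k)}$ and density $d\le d_0+\sum_i1/t_i\le d_0+1$.

Let $\ell$ be the largest multiple of its period that is at most $2cN$, and let $U_N$ consist of its tags with position in $[\ell]$. Then $|U_N|=d\ell\le2^{O(k^2)}N$. The tree $T$ has a layout on a template of length at most $\ell$, so its tags are in $U_N$.

By Definition~\ref{def:layout}(i), the adjacency of tags makes $U_N$ an induced-universal graph. The label of a vertex is the index of its tag in $U_N$, written with exactly $\log N+C_1k^2$ bits, for an absolute integer constant $C_1$. The decoder reads $N$ from the length of a label, looks up the two tags, and tests whether they are adjacent.
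\end{proof}

\section{Concluding Remarks}\label{sec:open}

All applications of Theorem~\ref{thm:step} together cost $O(1)$ bits. The term $k^2$ comes from Corollary~\ref{cor:base}, which we use on subtrees with $2^{2^{O(k)}}$ vertices and which spends $O(k)$ bits on each of the $O(k)$ entries of a record. Whether $\log n+O(k)$ bits suffice uniformly in $k$, as Gavoille and Labourel asked, remains open. It would also be useful to have explicit functions in Lemma~\ref{lem:slots}, as a step towards an efficient encoder and decoder.

\begin{thebibliography}{99}
\small
\bibitem{ADK17} S.~Alstrup, S.~Dahlgaard and M.~B.~T. Knudsen. Optimal induced universal graphs and adjacency labeling for trees. \emph{J. ACM} 64(4), Article 27, 2017.
\bibitem{AR02} S.~Alstrup and T.~Rauhe. Small induced-universal graphs and compact implicit graph representations. In \emph{Proc. FOCS}, 2002.
\bibitem{BH98} H.~L. Bodlaender and T.~Hagerup. Parallel algorithms with optimal speedup for bounded treewidth. \emph{SIAM J. Comput.} 27(6), 1998.
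\bibitem{DEGJMM21} V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek and P.~Morin. Adjacency labelling for planar graphs (and beyond). \emph{J. ACM} 68(6), 2021.
\bibitem{DGJMMW26} V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin and D.~R. Wood. Adjacency labelling for proper minor-closed graph classes. arXiv:2605.06616, 2026.
\bibitem{FPSS05} D.~Fotakis, R.~Pagh, P.~Sanders and P.~Spirakis. Space efficient hash tables with worst case constant access time. \emph{Theory Comput. Syst.} 38(2), 2005.
\bibitem{GL07} C.~Gavoille and A.~Labourel. Shorter implicit representation for planar graphs and bounded treewidth graphs. In \emph{Proc. ESA}, 2007.
\bibitem{KNR92} S.~Kannan, M.~Naor and S.~Rudich. Implicit representation of graphs. \emph{SIAM J. Discrete Math.} 5(4), 1992.
\bibitem{Pat08} M.~P\u{a}tra\c{s}cu. Succincter. In \emph{Proc. FOCS}, 2008.
\bibitem{RS86} N.~Robertson and P.~D. Seymour. Graph minors. II. Algorithmic aspects of tree-width. \emph{J. Algorithms} 7(3), 1986.
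\bibitem{Rot26a} N.~Rotbart. Adjacency labeling schemes of size $\log n+O(\log\log^\ast n)$ for graphs of bounded treewidth. arXiv:2611.03620, 2026.
\bibitem{Rot26b} N.~Rotbart. Tight B-trees for adjacency labeling. arXiv:2611.11444, 2026.
\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
For every $Z\subseteq V(G)$ there is a set $X$ of at most $k+1$ vertices such that each component of $G-X$ contains at most $|Z|/2$ vertices of $Z$~\cite{RS86}. (For $Z\ne\emptyset$, root a tree decomposition and take the bag of a deepest node whose subtree covers more than half of $Z$.) Regard the components as classes. While there are at least four, merge the two with the fewest vertices of $Z$. We end with at most three classes, with no edges between them, each containing at most $|Z|/2$ vertices of $Z$.

Let $\kappa=2k+3$, so that $K=3\kappa$. We recursively build a tree on a non-empty set $C$ with $|\partial C|\le2\kappa$, starting with $V(G)$. Apply the above to $Z=C$ and to $Z=\partial C$. Let $X^\ast$ consist of the two sets $X$ and one vertex of $C$, so that $|X^\ast|\le\kappa$. The two partitions into classes together split $C\setminus X^\ast$ into at most nine \emph{parts} $C'$, with no edges between them and with $|C'|\le|C|/2$. A vertex of $\partial C'$ is in $X^\ast$, or it is in $\partial C$ and in the same class of the second partition as $C'$. Hence $|\partial C'|\le\kappa+\kappa$. Arrange $Y=X^\ast\cap C$ as a path starting at the root, and attach the trees of the parts to its last vertex.

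Property (a) holds by construction. For $v\in Y$ we have $\partial T_v\subseteq\partial C\cup Y$, which gives (b). For (c), let $w$ be $K$ levels below $v\in Y$. The paths at the top of $C$ and of its parts have at most $\kappa$ vertices each, so $T_w$ lies in a part of a part $C'$ of $C$. Thus $|T_w|\le|C'|/2\le|T_v|/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slots}]
Choose all values of $h_M$ independently and uniformly. If some admissible set $X$ has no map $\chi$, then by Hall's theorem there are $j\ge2$ keys, with $j-1\le M/(1+\eps)$, whose $Dj$ values all lie in a set of $j-1$ slots. Since $(1+\eps)^D\ge2^{2L+4}=16N^2$, the probability of this is at most
\[
\sum_{j\ge2}N^jM^j(1+\eps)^{-Dj}\le\sum_{j\ge2}\Bigl(\frac{8N^2}{16N^2}\Bigr)^j=\frac12 .\qedhere
\]
\end{proof}

\end{document}
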